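\documentclass[12pt,leqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{asmp}[theo]{Setting}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Av}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\nb}{\bar n}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\zxz}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}
\title{Test vectors and uniform subconvexity for Waldspurger's and Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
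We prove a subconvexity bound for $L(1/2,\pi\times\pi_\chi)$ which is uniform in the cuspidal representation $\pi$ of $\GL_2/\Q$, in the quadratic field $E$, and in the Hecke character $\chi$ of $E$. There is no condition on ramification, archimedean types or conductor dropping. The main step is a bound for an arbitrary $\GL_2\times\GL_2$ $L$-function which saves a power of $C(\pi_1\times\tilde\pi_2)/C(\pi_2\times\tilde\pi_2)$, in all aspects at once and for all central characters.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the bound
\begin{equation}\label{goal}
L(1/2,\pi_1\times\tilde\pi_2)\ll C(\pi_1\times\tilde\pi_2)^{1/4-\delta}
\end{equation}
when both $\pi_1$ and $\pi_2$ vary. Here $\pi_1,\pi_2$ are unitary cuspidal automorphic representations of $\GL_2$ over $\Q$, $C(\cdot)$ is the analytic conductor, and $\delta>0$ and the implied constant are to be absolute. Since $\pi_1$ may be twisted by $|\det|^{it}$, the whole critical line is included.

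Of special interest is the case where one factor is the theta series $\pi_\chi$ of a Hecke character $\chi$ of a quadratic field $E$. These are the $L$-functions in Waldspurger's formula \cite{Wal}. We prove \eqref{goal} for all of them. For general pairs we prove it outside the \emph{QUE case}, in which $C(\pi_1\times\tilde\pi_2)$ is essentially equal to both $C(\pi_1\times\tilde\pi_1)$ and $C(\pi_2\times\tilde\pi_2)$.

\subsection{A brief history of the problem}
Michel and Venkatesh \cite{MV} proved \eqref{goal} with polynomial dependence on $C(\pi_2)$, and Humphries and Yang \cite{HY} made the exponents explicit. These results apply when one conductor is a small power of the other. Applied over $E$, \cite{MV} also treats $L(1/2,\pi\times\pi_\chi)$ for a \emph{fixed} field $E$.

Bounds in hybrid ranges were obtained for theta series in \cite{FW,HT}, and for coprime levels in \cite{HM,He,Ra}. Hu and Nelson \cite{HN} used minimal vectors to allow joint ramification at a supercuspidal place, with $E$ fixed, and reached the Weyl exponent in part of their range. Their joint ramification theorem stops at $C(\pi)=C(\pi_\chi)$, where the conductor can drop.

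The closest earlier work is that of Hu, Michel and Nelson \cite{HMN}. They proved the bound of Theorem \ref{main} below, over any number field, when both central characters are trivial and both archimedean components are bounded. They left the general case to a local conjecture. For Maass forms of level one, the spectral aspect was treated by Ye, and with explicit exponents in smaller ranges by Xu and by Wang; see \cite[\S1]{Wang}.

\subsection{Main results}
\begin{theo}\label{main}
There is an absolute $\delta>0$ such that, for all unitary cuspidal automorphic representations $\pi_1,\pi_2$ of $\GL_2/\Q$ and all $\epsilon>0$,
\[
L(1/2,\pi_1\times\tilde\pi_2)\ll_\epsilon C(\pi_1\times\tilde\pi_2)^{1/4+\epsilon}
\left(\frac{C(\pi_2\times\tilde\pi_2)}{C(\pi_1\times\tilde\pi_2)}\right)^{\delta}.
\]
\end{theo}

\begin{rem}
The fourth root of the same ratio of conductors is the size of the local toric integral in \cite[Theorem 1.2]{HN}. A simple case not covered by \cite{HMN} is that of newforms $f,g$ of bounded weight and the same prime level $p$, with distinct nontrivial nebentypus characters. The conductor is $\asymp p^3$, and we get $L(1/2,f\times\bar g)\ll p^{3/4-\delta'}$ for some $\delta'>0$.
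\end{rem}

The next result reduces what remains to the $L$-functions that govern quantum unique ergodicity (QUE). Below, $\sigma$ runs over the cuspidal representations and the unitary Eisenstein series of $\PGL_2/\Q$.

\begin{theo}\label{reduction}
Suppose that $\pi_2$ is tempered at every place, and that for some $A_0,\delta_0>0$ and all $\sigma$,
\begin{equation}\label{hyp}
|L(1/2,\pi_2\times\tilde\pi_2\times\sigma)|\le A_0\,C(\sigma)^{A_0}\,C(\pi_2\times\tilde\pi_2)^{1/2-\delta_0}.
\end{equation}
Then \eqref{goal} holds for every $\pi_1$, with $\delta$ and the implied constant depending only on $A_0,\delta_0$.
\end{theo}

\subsection{Application to Waldspurger's $L$-function}
Theta series satisfy \eqref{hyp}, so for them no exceptional range is left.

\begin{theo}\label{theta}
There is an absolute $\delta>0$ such that
\[
L(1/2,\pi\times\pi_\chi)\ll C(\pi\times\pi_\chi)^{1/4-\delta}
\]
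for every unitary cuspidal automorphic representation $\pi$ of $\GL_2/\Q$, every quadratic field $E$ and every unitary Hecke character $\chi$ of $E$. The implied constant is absolute.
\end{theo}

\begin{rem}
For example, this bounds the $L$-function of an elliptic curve over $\Q$ twisted by a ring class character, uniformly in the curve, the field and the character. We do not compute $\delta$, we work only over $\Q$, and we do not prove \eqref{hyp} for non-dihedral $\pi_2$.
\end{rem}

\subsection{Choice of test vectors and method}
At each place we factor the conductor as $P_v^2M_v^2R_v$ and construct test vectors adapted to this factorization. As in \cite{HMN} they are often translates of newforms, and at infinity they are often analytic newvectors \cite{JN}. For supercuspidal representations we use the Rankin--Selberg functional equation to show that $\pi_1$ and $\pi_2$ act in the same way on a common subspace of their Kirillov models. This works for all $p$, and needs no parametrization by types.

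The $L$-value is then controlled by a period against an incomplete Eisenstein series with about $R^{1/2}$ terms at each point, where $R=\prod R_v$. There are three cases.
\begin{enumerate}
\item If $R$ is large, we find cancellation in the Eisenstein series itself by the method of Burgess \cite{Bu}. The counting problem is akin to those in \cite{Ch,Ko,AS}. This case cannot occur when the central characters agree.
\item If $R$ is small and Theorem \ref{main} claims a saving, we use the amplification scheme of \cite{MV}. The spectral expansion used there would now be too long. We replace it by truncating one cusp form and proving equidistribution against \emph{bounded} test functions, by a device from \cite{Ve}.
\item In the QUE case we expand spectrally. For theta series the resulting $L$-functions factor, as observed by Sarnak \cite{Sa}.
\end{enumerate}

\subsection{Organisation of the paper}
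Section \ref{s2} fixes notation and Section \ref{s3} constructs the test vectors. Section \ref{s4} deduces the theorems from three propositions, one for each case above. These are proved in Sections \ref{s5}--\ref{s7}.

\section{Notations and preliminary results}\label{s2}

\subsection{Basics}
Let $G=\GL_2$, with upper triangular subgroup $B$ and standard maximal compact subgroups $K_v$. Give $[G]=\A^\times G(\Q)\backslash G(\A)$ volume $1$. Write
\[
n(x)=\zxz1x01,\qquad \nb(x)=\zxz10x1,\qquad a(y)=\zxz y001,\qquad F^g=F(\cdot\,g).
\]
Local representations are realized in their Whittaker models for the standard character $\psi$, with $\|W\|^2=\int|W(a(y))|^2d^\times y$. The groups $\Z_p$ and $\Z_p^\times$ have volume $1$. Conductor exponents are written $c(\cdot)$. The symbol $\Av$ denotes an average. A \emph{character} in a space of automorphic forms is a function $\beta\circ\det$, which we denote by $\beta$.

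\begin{asmp}\label{setting}
Let $\omega_i$ be the central character of $\pi_i$ and $\lambda_i(n)$ its Hecke eigenvalues. Put
\[
\omega=\omega_1\omega_2^{-1},\qquad C=C(\pi_1\times\tilde\pi_2)=\prod_vC_v,\qquad Y=C(\omega)=\prod_vY_v.
\]
These quantities and our $L$-function are unchanged if $\pi_1,\pi_2$ are twisted by the same unitary Hecke character. We always use the twist given by Proposition \ref{local}, for which $C(\pi_i)\ll C^{O(1)}$. Let $q$ be the product of the primes at which $\pi_1$ or $\pi_2$ ramifies. Put $S=\{\infty\}\cup\{p\mid q\}$ and $K^S=\prod_{p\nmid q}K_p$.

We write $X\pl X'$ if $|X|\ll_\epsilon C^\epsilon X'$ for all $\epsilon>0$. We use a parameter $Z$ with $C^{\epsilon_0}\le Z\le C$, where $\epsilon_0>0$ is fixed and $C$ is large in terms of $\epsilon_0$. Implied constants may depend on $\epsilon_0$, but exponents written $O(1)$ do not.
\end{asmp}

We use the following known facts.

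\emph{Bounds for coefficients.} The parameters of $L_p(s,\pi_i)$ have modulus at most $p^{7/64}$, and those of $L_p(s,\pi_1\times\tilde\pi_2)$ at most $p^{7/32}$ \cite{KS}. The convexity bound holds for $L(s,\pi_1\times\tilde\pi_2)$, and
\begin{equation}\label{RS}
L(1,\pi_i,\mathrm{Ad})=C^{o(1)},\qquad \sum_{n\le X}|\lambda_i(n)|^2\pl X\quad(X>0).
\end{equation}
See \cite{Iw,HL,Li}. When $X$ exceeds a large power of $C$, the last bound comes from the Rankin--Selberg asymptotic formula.

\emph{Mixing} (\cite[\S9.1]{Ve}, \cite[\S2.5]{MV}, with \cite{KS}). Let $F_1,F_2$ be square-integrable modulo the center, with the same unitary central character. Let $y\in\A^\times$ be $1$ outside a finite set $T$ of places, and put $\|y\|=\prod_v\max(|y|_v,|y|_v^{-1})$. Then
\begin{equation}\label{mix}
\langle F_1^{a(y)},F_2\rangle=\sum_\beta\beta(y)\langle F_1,\beta\rangle\langle\beta,F_2\rangle
+O\big(\|y\|^{-1/3}\mathcal S(F_1)\mathcal S(F_2)\big).
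\end{equation}
Here $\mathcal S(F)$ is the product of two factors. One is the square root of the dimension of the span of $F$ under $\prod_{p\in T}K_p$. The other is the $L^2$-norm of $F$ if $\infty\notin T$, and its archimedean Sobolev norm of order one if $\infty\in T$.

\emph{Lattices.} Let $\Lambda\subset\R^2$ have covolume $D$ and first minimum $\lambda$. A convex set of area $A$ and diameter $r$ contains $A/D+O(1+r/\lambda)$ points of $\Lambda$. The disc of radius $r$ about $0$ contains $O(r^2/D+r/\lambda)$ nonzero points, $O(1+r^2/D)$ primitive points and $O(r^2/D)$ bases. These follow at once on using a reduced basis.

\subsection{Unfolding and heights}
For $W_i\in\bigotimes_{v\in S}\pi_{i,v}$, let $\phi_i$ be the cusp form whose Whittaker function is $W_i$ times the normalized spherical function outside $S$. By \eqref{RS}, $\|\phi_i\|=C^{o(1)}\|W_i\|$.

Let $f$ be a function on $G(\A)$ with central character $\omega^{-1}$. Suppose it is left invariant under $B(\Q)$, $n(\A)$ and $a(y)$ for $|y|=1$, and right invariant under $K^S$. Write $f(r,x)=f(a(y)\nb(x))$ for $|y|=r$ and $x\in\Q_S$. Rankin--Selberg unfolding gives, with $c_S=C^{o(1)}$,
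\begin{multline}\label{unfold}
\int_{[G]}\phi_1\overline{\phi_2}(g)\sum_{\gamma\in B(\Q)\backslash G(\Q)}f(\gamma g)\,dg\\
=c_S\sum_{(n,q)=1}\lambda_1(n)\overline{\lambda_2(n)}\int_{\Q_S}\int_{\Q_S^\times}W_1\overline{W_2}(a(y)\nb(x))\,f(|y|/n,x)\frac{d^\times y}{|y|}\,dx .
\end{multline}

Let $\rho=(\rho_v)$ be positive numbers, equal to $1$ outside $S$. For $g\in G(\A)$ with bottom row $(c,d)$, put
\[
h_\rho(g)=|\det g|\prod_v\max(\rho_v|c|_v^2,\rho_v^{-1}|d|_v^2)^{-1}.
\]
Let $\Ht_\rho(g)=\max_\gamma h_\rho(\gamma g)$, and let $n_\rho(g,X)$ be the number of $\gamma\in B(\Q)\backslash G(\Q)$ with $h_\rho(\gamma g)\ge X$. We omit $\rho$ when $\rho=1$. By reduction theory, $\int_{\mathcal O}|F(gu)|^2du\ll\Ht(g)\|F\|^2$ for any fixed compact set $\mathcal O\subset\PGL_2(\A)$.

\begin{lem}\label{mass}
For all $W_i$, $\rho$ and $X>0$,
\[
\int_{[G]}|\phi_i(g)|^2\,n_\rho(g,X)\,dg\pl\|W_i\|^2/X,\qquad \int_{[G]}n_\rho(g,X)\,dg\pl1/X .
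\]
In particular, $|\phi_i|^2$ gives mass $\pl\|W_i\|^2/X$ to the set $\{\Ht_\rho\ge X\}$.
\end{lem}
\begin{proof}
We have $h_\rho(a(y)\nb(x))=|y|j(x)$, where $j(x)=\prod_{v\in S}\min(\rho_v,\rho_v^{-1}|x|_v^{-2})$ satisfies $\int j\le4^{|S|}$. Apply \eqref{unfold} to $(\phi_i,\phi_i)$ and the indicator function of $h_\rho\ge X$. The sum over $n$ is $\pl|y|j(x)/X$ by \eqref{RS}. The integral of $|W_i(a(y)\nb(x))|^2$ over $y$ is $\|W_i\|^2$. This proves the first bound, and the second is the same computation without $\phi_i$.
\end{proof}

\section{Local test vectors}\label{s3}

In local statements at a finite place, $\asymp$ and $\ll$ between conductors mean $=$ and $\le$.

\begin{prop}\label{local}
After a common twist of $\pi_1$ and $\pi_2$, we have $C(\pi_i)\ll C^{O(1)}$. Moreover there are a partition $S=S_1\sqcup S_2$ and numbers $P_v,M_v,R_v\ge1$ $(v\in S)$, which are independent of $Z$ and are powers of $p$ when $v=p$, with the following properties.
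\begin{enumerate}
\item $C_v\asymp P_v^2M_v^2R_v$ and $R_v^{1/2}\ll Y_v\ll M_vR_v$.
\item If $v\in S_1$ then $C_v(\pi_2\times\tilde\pi_2)\asymp P_v^2$. If $v\in S_2$ then $C_v(\pi_2\times\tilde\pi_2)\asymp P_v^2M_v^2$ and $C_v(\pi_1)\asymp P_v=R_v$.
\item For each $x_0\in\Q_v$ with $|x_0|\le1$ there are $W_i\in\pi_{i,v}$ of norm $\asymp1$. The vector $W_2$ is independent of $x_0$ if $v\in S_1$, and $W_1$ is independent of $x_0$ if $v\in S_2$. For $|x-x_0|\le1/M_v$, the measure $\nu_x=W_1\overline{W_2}(a(y)\nb(x))\,d^\times y$ is as follows.
\begin{itemize}
\item If $v=p$, it gives mass $p^{-j}b(p^j)$ to $\{|y|=P_pp^{-j}\}$. Here $\sum_jb(p^j)p^{-js}$ is independent of $x,x_0$, and is a product of at most two factors $(1-\alpha p^{-s})^{-1}$ with $|\alpha|\le p^{7/32}$.
\item If $v=\infty$, it is within $O(1/Z)$, in total variation, of a probability measure supported on $y=Z^{20}P_\infty(1+O(1/Z))$.
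\end{itemize}
\item If $p\in S_2$, then $W_1$ is an eigenvector for a subgroup of $K_p$ of index at most $2R_p$. If $\infty\in S_2$, then the first derivatives of $W_1$ have norm $\ll(ZR_\infty)^{O(1)}$.
\end{enumerate}
\end{prop}

A Hecke character of $\Q$ may be prescribed freely on $\R_{>0}$ and on finitely many of the groups $\Z_p^\times$. So the twist can be chosen place by place, and we drop the subscript $v$.

We have $\nb(x)a(\varpi)=a(\varpi)\nb(\varpi x)$. It is therefore enough to construct vectors for the ranges
\[
|x_0|\le1/P,\qquad|x-x_0|\le1/(PM),
\]
with $\nu_x$ located at $|y|=1$ in place of $|y|=P$. We then translate them by $a(\varpi)$, where $|\varpi|=1/P$. At infinity, $P$ is to be replaced by $Z^{20}P$ in this reduction.

We often use the following \emph{standard choice}, starting from vectors $W_i^0\in\pi_i$. If $v\in S_1$, take $W_2=W_2^0$ and $W_1=\pi_1(\nb(-x_0))W_1^0$. If $v\in S_2$, interchange the two indices.

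At a finite place, recall that a discrete series representation $\pi_0$ of minimal conductor among its twists satisfies \cite[Proposition 3.4]{Tu}
\begin{equation}\label{tunnell}
c(\pi_0\otimes\alpha)=\max(c(\pi_0),2c(\alpha)).
\end{equation}
Since $\tilde\pi_0\simeq\pi_0\otimes\omega_{\pi_0}^{-1}$, it follows that $2c(\omega_{\pi_0})\le c(\pi_0)$.

\subsection{$\pi_2$ is a principal series or a special representation}
We make the standard choice, with $W_i^0$ the newform satisfying $W_i^0(1)=1$. This is fixed by $\nb(x)$ for $|x|\le1/C(\pi_i)$. In each case below we will have $C(\pi_2)=P$, $C(\pi_1)\le PM$ if $p\in S_1$, and $C(\pi_1)=P$, $C(\pi_2)=PM$ if $p\in S_2$. Thus (3) holds with $b(p^j)=\lambda_1(p^j)\overline{\lambda_2(p^j)}$; note that for $p\mid q$ one of the two $L$-factors has degree at most one. Property (4) holds because $W_1$ is a translate of the newform. It remains to check (1) and (2). Put $y=c(\omega)$.

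Let $\pi_2=\mu\boxplus\nu$. Order the characters so that $a=c(\pi_1\otimes\mu^{-1})\le b=c(\pi_1\otimes\nu^{-1})$, and twist so that $\mu$ is unramified. Put $t=c(\nu)$. Then $C=p^{a+b}$ and $C(\pi_2\times\tilde\pi_2)=p^{2t}$.

If $a<t$, then $b=2t$ and $y=t$. We put $p\in S_2$, with $P=R=p^a$ and $M=p^{t-a}$.

If $a\ge t$, we put $p\in S_1$, with $P=p^t$, $M=p^{a-t}$ and $R=p^{b-a}$. We must show that
\[
b-a\le2y,\qquad y+t\le b.
\]
The contragredient of $\pi_1\otimes\nu^{-1}$ is $\pi_1\otimes\mu^{-1}\omega^{-1}$, which gives the first inequality. For the second, suppose first that $\pi_1=\alpha\boxplus\beta$. The distance $d(\xi,\xi')=c(\xi/\xi')$ is ultrametric, so it satisfies the four point inequality. With $\alpha'=\nu/\beta$, this gives
\[
t+y=d(1,\nu)+d(\alpha,\alpha')\le\max\{d(1,\alpha)+d(\nu,\alpha'),\ d(1,\alpha')+d(\nu,\alpha)\}=\max(a,b).
\]
If instead $\pi_1=\pi_0\otimes\alpha$ as in \eqref{tunnell}, then $c(\omega_{\pi_0})$, $c(\alpha)$ and $c(\alpha/\nu)$ are all at most $b/2$. Hence so are $t$ and $y$.

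Now let $\pi_2$ be special, twisted to have conductor $p$. Put $a=c(\pi_1)$ and $p\in S_1$, with $P=p$ and $PM=p^{\max(a,1)}$. Suppose that $\pi_1$ is a principal series with exactly one unramified character. Then $C=p^{2a+1}$ and $y=a$, and we take $R=p$. In all other cases $C=(PM)^2$ and $y\le\max(a,1)-1$, and we take $R=1$.

\subsection{$\pi_2$ is supercuspidal}
Twist so that $n=c(\pi_2)$ is minimal. Then $c(\pi_2\times\tilde\pi_2)=2\lceil n/2\rceil$ by \cite[Theorem 6.5]{BHK}. Let $r=c(\pi_1\times\tilde\pi_2)$. Put $p\in S_1$, with
\[
P=p^{\lceil n/2\rceil},\qquad PM=p^{\lfloor r/2\rfloor},\qquad R=p^{r-2\lfloor r/2\rfloor}.
\]
Let $\mathcal V$ be the space of functions on $\Z_p^\times$ invariant under $1+p^{\lfloor n/2\rfloor}\Z_p$. It lies in the Kirillov models of both $\pi_1$ and $\pi_2$.

\begin{lem}\label{sc}
We have $M\ge1$ and $R\le Y\le MR$. The space $\mathcal V$ is stable under $\pi_2(\nb(x))$ for $|x|\le1/P$. For $W\in\mathcal V$ and $|x|\le1/(PM)$ we have $\pi_1(\nb(x))W=\pi_2(\nb(x))W$.
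\end{lem}

Given the lemma, take $W_2=1_{\Z_p^\times}$ and $W_1=\pi_1(\nb(-x_0))\pi_2(\nb(x_0))W_2$. Then (3) holds, with $b(p^j)=0$ for $j\ne0$. The lemma also shows that $1_{\Z_p^\times}\in\pi_1$ is fixed by $\nb(p^r\Z_p)$, so $c(\pi_1)\le r$.

\begin{proof}
Let $w$ be the Weyl element. By \cite[\S37.3]{BH}, $\pi_2(w)$ sends $\mu1_{|y|=p^j}$ to a multiple of $\mu^{-1}\omega_21_{|y|=p^{j'}}$, where $j'=c(\pi_2\otimes\mu^{-1})-j$. By \eqref{tunnell}, $\pi_2(w)\mathcal V$ therefore consists of the functions on $|y|=p^n$ invariant under $1+p^{\lfloor n/2\rfloor}\Z_p$. This space is stable under multiplication by $\psi(xy)$ for $|x|\le1/P$, which proves the stability of $\mathcal V$.

The same formula shows, for $W\in\mathcal V$ and \emph{all} $x$, that $\pi_2(\nb(x))W$ is supported on $|y|\ge1$ and that $\pi_2(wn(x))W$ is supported on $|y|\ge p^n$. Let $W_i$ be the Whittaker function of $W$ in $\pi_i$. If $W_2(g)\ne0$, the bottom row $(y_1,y_2)$ of $g$ thus satisfies
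\begin{equation}\label{supp}
|y_1|^2\le p^{-n}|\det g|,\qquad|y_2|^2\le|\det g| .
\end{equation}

If $\pi_1$ is an unramified twist of $\pi_2$, then $M=R=Y=1$ and the lemma is clear. Otherwise $L(s,\pi_1\times\tilde\pi_2)=1$. For a Schwartz function $\Phi$ on $\Q_p^2$, put
\[
\hat\Phi(y_1,y_2)=\iint\Phi(x_1,x_2)\psi(x_1y_2-x_2y_1)\,dx_1dx_2 .
\]
Compare coefficients of $p^{-s}$ in the local functional equation \cite[Theorem 14.8]{Ja}. This gives a constant $\gamma$, independent of $\Phi$, such that
\[
\int_{|\det g|=1}W_1\overline{W_2}(g)\Phi((0,1)g)\,dg=\gamma\int_{|\det g|=p^r}W_1\overline{W_2}(g)\hat\Phi((0,1)g)\,\omega^{-1}(\det g)\,dg ,
\]
with integrals taken modulo $n(\Q_p)$. Put $k=\lfloor(r-n)/2\rfloor$. By \eqref{supp}, the right side is unchanged when $\Phi$ is translated by an element of $p^{\lfloor r/2\rfloor}\Z_p\times p^k\Z_p$. The left side is a nonzero constant times $\iint\Phi\,\mathcal G$, where for $x_2\neq0$
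\[
\mathcal G(x_1,x_2)=\omega(x_2)\int_{|y|=|x_2|^{-2}}W_1\overline{W_2}(a(y)\nb(x_1/x_2))\,d^\times y .
\]
So $\mathcal G$ is invariant under these translations.

Take $\|W\|=1$. Then $\mathcal G(0,x_2)=\omega(x_2)1_{\Z_p^\times}(x_2)$, and hence $k\ge\max(1,c(\omega))$. This gives $M\ge1$. It also gives $Y\le MR$, because $k\le\lceil r/2\rceil-\lceil n/2\rceil$. Next, $\mathcal G(x,1)=\mathcal G(0,1)=1$ for $|x|\le1/(PM)$. This is the case of equality in the Cauchy--Schwarz inequality, so $\pi_1(\nb(x))W=\pi_2(\nb(x))W$.

It remains to see that $r$ is even when $\omega$ is unramified. If $\pi_1$ is special, $r$ is twice the conductor exponent of a twist of $\pi_2$. Otherwise the tensor product of the Langlands parameters of $\pi_1$ and $\tilde\pi_2$ is orthogonal, with trivial determinant, on the inertia group. Such a representation has even Artin conductor by Serre's theorem \cite{Se}.
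\end{proof}

\subsection{The real place}
Let $\{a_i,b_i\}$ be the infinitesimal character of $\pi_i$. These are the exponents of the inducing characters for a principal series, and they are $it\pm(k-1)/2$ for a discrete series of weight $k$. Put $z=a_1+b_1-a_2-b_2$. Then $Y\asymp1+|z|$, and $C$ is comparable to the product of $1+|u-u'|$ over $u\in\{a_1,b_1\}$, $u'\in\{a_2,b_2\}$.

Let $\partial=y\,d/dy$. The Casimir relation shows that the generator of $\nb(\R)$ acts in the Kirillov model by
\[
\mathcal F_i=-\frac1{2\pi iy}\big(\partial-\tfrac12-a_i\big)\big(\partial-\tfrac12-b_i\big).
\]
Fix a unit vector $W^0\in C_c^\infty(1,1+1/Z)$ with $\|\partial^jW^0\|\ll_jZ^j$. Then
\begin{equation}\label{newv}
\|\pi_i(\nb(x))W^0-W^0\|\le|x|\,\|\mathcal F_iW^0\|\ll|x|Z^2C(\pi_i).
\end{equation}

Suppose that $\pi_2$ is a principal series. Put $T=1+|a_2-b_2|$, and order $a_2,b_2$ so that
\[
A=(1+|a_1-a_2|)(1+|b_1-a_2|)\ \le\ A'=(1+|a_1-b_2|)(1+|b_1-b_2|).
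\]
Twist so that $a_2$ is real. Then $C(\pi_1)\asymp A$, $C(\pi_2)\asymp T$ and $C\asymp AA'$. If $A\le T/10$, then $A'\asymp T^2$ and $Y\asymp T$. We put $\infty\in S_2$, with $P=R=A$ and $M=T/A$.

If $A>T/10$, we put $\infty\in S_1$, with $P=T$, $M=\max(1,A/T)$ and $R=A'/A$. The identity
\[
(a_1-b_2)(b_1-b_2)-(a_1-a_2)(b_1-a_2)=(a_2-b_2)z,
\]
together with the trivial bounds $T,Y\ll A'$, gives $TY\ll A'$. That is, $Y\ll MR$. The relations $a_1-b_2=z-(b_1-a_2)$ and $b_1-b_2=z-(a_1-a_2)$ give $R\ll Y^2$. In both cases the standard choice with $W_1^0=W_2^0=W^0$ satisfies (3) and (4), by \eqref{newv}.

Suppose now that $\pi_2$ is a discrete series of weight $k$. Twist so that $a_2=-b_2=h=(k-1)/2$. Put $\infty\in S_1$, with $P=k$, $R=1$ and $M=\max(1,C^{1/2}/k)$. The triangle inequality gives $k\ll C^{1/2}$. By unitarity, the two numbers $(a_1\pm h)(b_1\pm h)$ have the same modulus, which is therefore $\ll C^{1/2}$. Taking their sum and their difference gives
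\begin{equation}\label{ds}
|a_1b_1+h^2|+k|z|\ll C^{1/2}.
\end{equation}
In particular $Y\ll M$. We also have
\[
\mathcal F_1-\mathcal F_2=\frac1{2\pi iy}\Big(z\big(\partial-\tfrac12\big)-a_1b_1-h^2\Big).
\]
If $k\le Z^{10}$, then $\|\mathcal F_2W^0\|\ll Z^{12}P$ and $\|\mathcal F_1W^0\|\ll Z^{12}PM$. The standard choice then works as before.

Let $k>Z^{10}$. Take for $W_2$ the unit vector proportional to $y^{k/2}e^{2\pi i\tau_0y}1_{y>0}$, with $\tau_0=ik/4\pi$. This is a translate of the lowest weight vector. So $w_x=\pi_2(\nb(x))W_2$ has the same form, with $\tau_0$ replaced by $\tau_0/(1+x\tau_0)$.

For $|x|\ll Z^{-20}/k$, the measure $|w_x|^2d^\times y$ is a Gamma distribution with mean $1+O(Z^{-20})$ and variance $O(1/k)$. All but $O(1/Z)$ of its mass lies on $y=1+O(1/Z)$. Also $\|y^{-1}w_x\|\ll1$ and $\|y^{-1}\partial w_x\|\ll k$. Hence $\|(\mathcal F_1-\mathcal F_2)w_x\|\ll C^{1/2}$ by \eqref{ds}.

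As $k>2$, the vector $w_x$ lies in the closure of $C_c^\infty(\R^\times)$ for the graph norm of $\mathcal F_1$. We may therefore differentiate $\pi_1(\nb(-x))w_x$ in $x$, and we find
\[
\|\pi_1(\nb(x-x_0))w_{x_0}-w_x\|\ll|x-x_0|\,C^{1/2}\ll Z^{-20}
\]
in the required range. Take $W_1=\pi_1(\nb(-x_0))(\varphi w_{x_0})$, where $\varphi\in C_c^\infty(\R_{>0})$ is a fixed function equal to $1$ near $1$. Then (3) holds.

The bound $C(\pi_i)\ll C^{O(1)}$ is visible in each of the cases above. This completes the proof of Proposition \ref{local}.

\section{The global period and the proof of the main theorems}\label{s4}

Put
\[
M=\prod_{v\in S}M_v,\qquad M'=\prod_{v\in S_1}M_v,\qquad R=\prod_{v\in S}R_v .
\]
Proposition \ref{local} gives
\begin{equation}\label{Delta}
C/C(\pi_2\times\tilde\pi_2)\asymp M'^2R,\qquad R^{1/2}\ll Y\ll MR .
\end{equation}

\subsection{Reduction to smooth sums}
Extend $b$ to a multiplicative function by $b(n)=\lambda_1(n)\overline{\lambda_2(n)}$ for $(n,q)=1$. Define $b^\sharp$ by
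\[
D(s)=\sum b^\sharp(n)n^{-s}=L^S(2s,\omega)\sum b(n)n^{-s}.
\]
Then $D(s)$ and $L(s,\pi_1\times\tilde\pi_2)$ differ only in the Euler factors at $q$. Their ratio has modulus $C^{o(1)}$ for $\operatorname{Re}s\ge1/4$. By \eqref{RS}, $\sum_{n\le X}(|b(n)|+|b^\sharp(n)|)\pl X$.

Define $\tau\in\R$ by $\omega_\infty(r)=r^{-2i\tau}$ for $r>0$. The only possible pole of $D$ in this half-plane is a simple one at $1+i\tau$. Fix $V_0\in C_c^\infty(\R_{>0})$ with $\sum_{j\in\Z}V_0(2^jr)=1$, and put
\[
V(r)=\sqrt r\,\big(V_0(r)-4^{1/2+i\tau}V_0(4r)\big).
\]
Then
\begin{equation}\label{vanish}
\int_0^\infty V(r)r^{i\tau}d^\times r=0 .
\end{equation}
Let $\Sigma(N)=\sum_nb(n)n^{-1}V(n/N)$, and define $\Sigma^\sharp(N)$ in the same way with $b^\sharp$. Both are $\pl1$.

\begin{lem}\label{afe}
Suppose that one of the bounds $\Sigma(N)\pl1/Z$ and $\Sigma^\sharp(N)\pl1/Z$ holds throughout the range
\begin{equation}\label{range}
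C^{1/2}Z^{-3}\le N\le C^{1/2}Z .
\end{equation}
Then $L(1/2,\pi_1\times\tilde\pi_2)\pl C^{1/4}Z^{-1/4}$.
\end{lem}
\begin{proof}
We have $\Sigma^\sharp(N)=\sum_{(r,q)=1}\omega_S(r)^{-1}r^{-2}\Sigma(N/r^2)$, and the terms with $r>Z$ contribute $\pl1/Z$. So in either case $\Sigma^\sharp(N)\pl1/Z$ for $C^{1/2}/Z\le N\le X:=C^{1/2}Z$. The Mellin transform $\tilde V_*$ of $V_*(r)=\sum_{j\ge0}V_0(2^jr)$ decays rapidly, and its only pole is at $0$, with residue $1$. Now
\[
\sum_{N=2^{-j}X,\ j\ge0}\sqrt N\,\Sigma^\sharp(N)=\frac1{2\pi i}\int_{(1)}D(\tfrac12+s)\,(1-4^{1/2+i\tau-s})\,\tilde V_*(s)X^s\,ds .
\]
The left side is $\pl C^{1/4}Z^{-1/2}$. Move the contour to $\operatorname{Re}s=-1/4$. The pole of $D$ is cancelled, and the residue at $0$ is $(1-4^{1/2+i\tau})D(1/2)$. By convexity the new integral is $\pl C^{3/8}X^{-1/4}=C^{1/4}Z^{-1/4}$.
\end{proof}

\subsection{The period}
Put $H=N/(Z^{20}M\prod_vP_v)$. In the range \eqref{range},
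\begin{equation}\label{H}
Z^{-23}R^{1/2}\ll H\ll Z^{-19}R^{1/2}.
\end{equation}
Fix a nonnegative $w\in C_c^\infty(-1,1)$ of integral $1$. Put
\[
\Omega(u_1,u_2)=w(u_1/u_2)\,u_2^{-2}V(u_2^2),\qquad\theta(d)=\omega_S(d)^{-1}\prod_{p\mid q}1_{\Z_p^\times}(d_p).
\]
The function $\Omega$ is smooth with bounded derivatives, and is supported where $|u_1|\le|u_2|\asymp1$.

For $g\in G(\A)$, let $\Lambda(g)=\{\xi\in\Q^2:\xi g_f\in\hat\Z^2\}$. Write $\xi g=(c,d)$, and define
\[
\E_0(g)=\frac12\sum_{\xi\in\Lambda(g)\text{ primitive}}\theta(d)\,\Omega\Big(\frac{\xi g_\infty}{\sqrt{H|\det g|}}\Big),\qquad\E(g)=\E_0(g\,a(m)).
\]
Here $m\in\Q_S^\times$ has $m_\infty>0$ and $|m|_v=M_v$. Define $\E^\sharp$ in the same way, summing over all nonzero $\xi$. Both $\E$ and $\E^\sharp$ have central character $\omega^{-1}$.

The points at which $\Omega$ is evaluated in $\E_0(g)$ lie in a lattice of covolume $1/H$ and first minimum $\asymp(H\Ht(g))^{-1/2}$. Hence
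\begin{equation}\label{triv}
\E(g)\ll1+H,\qquad\E^\sharp(g)\ll H+\sqrt{H\Ht(g\,a(m))}.
\end{equation}
Note that $\Ht(g\,a(m))=\Ht_\rho(g)$ with $\rho_v=M_v$.

Let $\mathcal X=\{x\in\Q_S:|x|_v\le1\text{ for all }v\}$, with its probability measure. For $x\in\mathcal X$, let $\phi_{1,x},\phi_{2,x}$ be the cusp forms given by Proposition \ref{local} with $x_0=x$. Thus $\phi_{i,x}$ depends only on the coordinates of $x$ in $S_i$.

\begin{lem}\label{period}
For every $x\in\mathcal X$,
\[
\frac1{c_SH}\int_{[G]}\phi_{1,x}\overline{\phi_{2,x}}(g)\,\E(g\,\nb(-x))\,dg=\Sigma(N)+O_\epsilon(C^\epsilon/Z).
\]
The same holds with $\E^\sharp$ and $\Sigma^\sharp$.
\end{lem}
\begin{proof}
The function $\E(g\,\nb(-x))$ is a sum as in \eqref{unfold}, with
\[
f(r,x')=MHr\,V\Big(\frac1{MHr}\Big)\,w(M_\infty(x'-x)_\infty)\prod_{p\mid q}1_{|x'-x|_p\le1/M_p}.
\]
The weight in $x'$ has integral $1/M$, and Proposition \ref{local}(3) applies on its support. Inserting it in \eqref{unfold} gives $\Sigma(N)$. The archimedean errors contribute $\pl1/Z$, since $V$ is Lipschitz and the sum of $|b(n)|/n$ over any dyadic range is $\pl1$. Finally, $\E^\sharp$ is the sum over $(r,q)=1$ of $\omega_S(r)^{-1}$ times the series $\E$ with $H$ replaced by $H/r^2$.
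\end{proof}

\subsection{The proof of Theorems \ref{main}, \ref{reduction} and \ref{theta}}
We need the following three propositions. In each of them $N$ lies in the range \eqref{range}.

\begin{prop}\label{PA}
There is an absolute $A_1$ such that $\Sigma^\sharp(N)\pl1/Z$ whenever $R\ge Z^{A_1}$.
\end{prop}

\begin{prop}\label{PB}
For every $A$ there is $A'$ such that $\Sigma(N)\pl1/Z$ whenever $R\le Z^A$ and $M'\ge Z^{A'}$.
\end{prop}

\begin{prop}\label{PC}
Assume the hypotheses of Theorem \ref{reduction}. For every $A$ there is $A'=A'(A,A_0,\delta_0)$ such that $\Sigma(N)\pl1/Z$ whenever $MR\le Z^A$ and $C(\pi_2\times\tilde\pi_2)\ge Z^{A'}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Delta=C/C(\pi_2\times\tilde\pi_2)$. If $\Delta\le C^\epsilon$, the convexity bound suffices. Otherwise let $A'$ correspond to $A=A_1$ in Proposition \ref{PB}, and take $Z=\Delta^{1/(A_1+2A'+1)}$. By \eqref{Delta}, one of Propositions \ref{PA} and \ref{PB} applies. Now use Lemma \ref{afe}.
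\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Put $\Delta_i=C/C(\pi_i\times\tilde\pi_i)$ and $Z=C^\eta$, with $\eta>0$ small. If $\Delta_1\ge Z$ or $\Delta_2\ge Z$, apply Theorem \ref{main} to the pair in one order or the other. So assume that $\Delta_1,\Delta_2<Z$.

Proposition \ref{local}, with the roles of $\pi_1,\pi_2$ reversed, gives $C_v(\pi_1\times\tilde\pi_1)\ll C_v$ at every place. For $v\in S_2$ we also have $C_v(\pi_1\times\tilde\pi_1)\ll C_v(\pi_1)^2\asymp P_v^2$. So $M/M'\ll\Delta_1$, and $MR\ll Z^2$ by \eqref{Delta}. As $C(\pi_2\times\tilde\pi_2)\ge C/Z$, Proposition \ref{PC} applies when $\eta$ is small enough. Now use Lemma \ref{afe}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theta}]
By \cite[Theorem 1.1]{MV}, $L(1/2,\Pi)\ll C(\Pi)^{1/4-\delta}$ for unitary automorphic representations $\Pi$ of $\GL_1$ and $\GL_2$ over $\Q$. This settles the case where $\pi_\chi$ is not cuspidal. Otherwise $\pi_2=\tilde\pi_\chi$ is tempered, and
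\[
L(s,\pi_2\times\tilde\pi_2\times\sigma)=L(s,\sigma)\,L(s,\sigma\otimes\eta_E)\,L(s,\sigma\times\pi_{\chi/\chi^c}).
\]
Here $\eta_E$ is the quadratic character of $E$, and $\chi^c$ is the Galois conjugate of $\chi$. Also $C(\pi_2\times\tilde\pi_2)\asymp C(\eta_E)C(\pi_{\chi/\chi^c})$.

Bound the last factor by Theorem \ref{main} if $\sigma$ and $\pi_{\chi/\chi^c}$ are both cuspidal, and bound all other factors by \cite{MV}. Since $C(\sigma\times\Pi)\ll C(\sigma)^{O(1)}C(\Pi)^2$, this gives \eqref{hyp} with absolute constants. Theorem \ref{reduction} now applies.
\end{proof}

\section{Proof of Proposition \ref{PA}}\label{s5}

Throughout this section $R$, and hence $H$, exceeds a large power of $Z$. We write $M_f,R_f$ for the finite parts of $M,R$.

Call $g$ \emph{good} if $\Ht(g)\le Z^2$ and $\Ht_\rho(g)\le Z^2$ for all $\rho_v=R_v'^{-1/2}$, where $R'_\infty=R_\infty$ and $R'_f$ runs over the divisors of $R_f$. Put
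\[
\mathcal X_g=\{x\in\mathcal X:\Ht(g\,\nb(-x)a(m))\le Z^2\}.
\]

\begin{lem}\label{burgess}
If $g$ is good, then $\int_{\mathcal X_g}|\E^\sharp(g\,\nb(-x))|\,dx\pl HZ^{-2}$.
\end{lem}

We first deduce the proposition. Average the $\sharp$ version of Lemma \ref{period} over $x\in\mathcal X$. By \eqref{triv} and Lemma \ref{mass}, the pairs $(g,x)$ with $x\notin\mathcal X_g$ contribute $\pl1/Z$; here one splits dyadically according to the height. For the other pairs $\E^\sharp\ll H$, so those with $g$ not good contribute $\pl Z^{-2}$.

For good $g$, Lemma \ref{burgess} gives $\int_{\mathcal X_g}|\E^\sharp|^2\pl H^2Z^{-2}$. The forms $\phi_{1,x}$ and $\phi_{2,x}$ depend on disjoint sets of coordinates. So the Cauchy--Schwarz inequality in $x$ bounds the remaining contribution by
\[
\pl\frac1Z\int_{[G]}\big(\Av_x|\phi_{1,x}(g)|^2\big)^{1/2}\big(\Av_x|\phi_{2,x}(g)|^2\big)^{1/2}dg\pl\frac1Z .
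\]
It remains to prove Lemma \ref{burgess}.

\subsection{Short character sums}
Let $q_0$ be the product of the $p\mid q$ with $M_pR_p=1$. Let $\theta^*$ be $\theta$ with the factors at $q_0$ removed. For $d$ integral at $q$,
\begin{equation}\label{sieve}
\theta(d)=\sum_{e\mid q_0}\mu(e)\theta_e(d),\qquad\theta_e(d)=\theta^*(d)1_{e\mid d}.
\end{equation}
Tile $\R\times\prod_{p\mid q}\Z_p$ by \emph{cells}, which are translates of $[0,1/(M_\infty R_\infty))\times\prod M_pR_p\Z_p$. Put $J=\lfloor Z^5\rfloor$ and
\[
T(\alpha)=\frac1J\sum_{1\le j\le J}\theta(\alpha+j).
\]

\begin{lem}\label{cells}
Let $k\ge1$ be fixed, and suppose that $R\ge Z^{A(k)}$ with $A(k)$ large. Then the set of $\alpha$ with $|\alpha_\infty|\asymp Z^7$ and $|T(\alpha)|\ge Z^{-2}$ meets $\pl MRZ^{22-k}$ cells.
\end{lem}
\begin{proof}
By \eqref{sieve}, $T(\alpha)\pl\max_I|T_I(\alpha)|$. Here $T_I(\alpha)=J^{-1}\sum_{j\in I}\theta^*(\alpha+j)$, and $I$ runs over the $O(J^3)$ arithmetic progressions in $[1,J]$. Since $Y_v\ll M_vR_v$, each $T_I$ varies by $O(Z^{-7})$ on a cell in our region. The region contains $O(MRZ^7)$ cells. By Markov's inequality, it suffices to prove that the average of $|T_I|^{2k}$ over the region is $\pl J^{-k}$.

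Expand the power. There are $O(J^k)$ tuples $(j_1,\dots,j_{2k})$ in which no value occurs exactly once, and these are acceptable. Take a tuple in which $j_0$ occurs exactly once, and put $F(\alpha)=\prod(\alpha+j_i)^{\pm1}$. Then $F'/F=Q(\alpha)/\prod_j(\alpha+j)$, with the product over the distinct values $j$. The polynomial $Q$ has integer coefficients and degree less than $2k$. The integer $\mathfrak d=Q(-j_0)$ satisfies $0<|\mathfrak d|\le J^{2k}$. The average for this tuple factors over the places.

If $Y_p=p$ and $p\nmid\mathfrak d$, the local factor is $O_k(p^{-1/2})$ by Weil's bound. If $Y_p=p^y$ with $y\ge2$, put $l=\lfloor y/2\rfloor$. Averaging over cosets of $p^{y-l}\Z_p$ restricts the integral to the set where $Q(\alpha)\equiv0\bmod p^l$. By Lagrange interpolation this set has measure $\ll_k(p^{-l}/|\mathfrak d|_p)^{1/2k}$. So every finite factor is $\ll_k|\mathfrak d|_p^{-1}Y_p^{-1/6k}$.

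At infinity, the set where $|Q|\le Y_\infty^{-1/2}$ has measure $\ll_kY_\infty^{-1/4k}$. On its complement the first derivative test applies. So this factor is $\ll Z^{O_k(1)}Y_\infty^{-1/4k}$.

The whole average is therefore $\pl Z^{O_k(1)}Y^{-1/6k}$. By \eqref{Delta} this is $\pl J^{-k}$ when $A(k)$ is large.
\end{proof}

\subsection{Shifting}
We may multiply $g$ on the left by $G(\Q)\R_{>0}$. As $\Ht(g)\le Z^2$, we can arrange that
\[
g_f\in\prod K_p,\qquad|\det g_\infty|=1/(MH),\qquad\|g_\infty^{-1}\|\ll Z(MH)^{1/2}.
\]
For $\xi,\xi'\in\Q^2$ write $\xi g=(c,d)$ and $\xi'g=(c',d')$. For $x\in\mathcal X_g$ put
\[
\Lambda_x=\{\xi\in\Z^2:|c-xd|_p\le1/M_p\text{ for }p\mid q\},\qquad\iota(\xi)=(M_\infty(c-xd)_\infty,\ d_\infty).
\]
Then $2\E^\sharp(g\,\nb(-x))=\sum_{\xi\in\Lambda_x}\theta(d)\Omega(\iota\xi)$. The lattice $\iota\Lambda_x$ has covolume $1/H$ and first minimum $\gg Z^{-1}H^{-1/2}$.

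Let $\mathcal A_x$ be the set of $\xi'\in\Lambda_x$ such that $\iota\xi'\in[0,Z^{-7}]\times[Z^{-7},2Z^{-7}]$ and $d'$ is a unit at every $p\mid q$. For $e\mid q$, the condition $e\mid d'$ defines a sublattice of index $e$. Inclusion--exclusion therefore gives $HZ^{-14}\pl\#\mathcal A_x$.

Replace $\xi$ by $\xi+j\xi'$, and average over $j\le J$ and $\xi'\in\mathcal A_x$. This changes $\Omega(\iota\xi)$ by $O(Z^{-2})$. Hence
\begin{equation}\label{shift}
\E^\sharp(g\,\nb(-x))\ll HZ^{-2}+\frac1{\#\mathcal A_x}\sum_{\xi'\in\mathcal A_x}\ \sum_{\xi\in\Lambda_x,\ \Omega(\iota\xi)\ne0}|T(d/d')| .
\end{equation}
Here $|d/d'|_\infty\asymp Z^7$. For given $\xi'$, the $\xi$ with $|\det(\iota\xi,\iota\xi')|\le Z^{-9}$ lie in a strip of width $O(Z^{-2})$. There are $O(HZ^{-2})$ of them, so they may be discarded.

Let $\mathcal G$ be the set of matrices $\gamma$, with rows $\xi,\xi'$, that remain for at least one $x\in\mathcal X_g$. Put $\alpha(\gamma)=d/d'$. Each $\gamma$ occurs for a set of $x$ of measure $O(1/M)$. Moreover
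\begin{equation}\label{gam}
\gamma\in M_2(\Z),\qquad\|\gamma\|\ll Z(MH)^{1/2},\qquad|\det\gamma|\ge Z^{-9}M_fH .
\end{equation}

\begin{lem}\label{energy}
The number of pairs $\gamma_1,\gamma_2\in\mathcal G$ with $\alpha(\gamma_1),\alpha(\gamma_2)$ in the same cell is $\pl Z^{17}MH^2$.
\end{lem}

Assume this for the moment. By Lemma \ref{cells}, \eqref{H} and the Cauchy--Schwarz inequality, the number of $\gamma\in\mathcal G$ with $|T(\alpha(\gamma))|\ge Z^{-2}$ is $\pl MH^2Z^{43-k/2}$. Integrating \eqref{shift} over $\mathcal X_g$ then gives $\pl HZ^{-2}+HZ^{57-k/2}$. The choice $k=120$ proves Lemma \ref{burgess}.

\subsection{Proof of Lemma \ref{energy}}
At each $v\in S$ we have
\[
\gamma_ig=n(\alpha_i)\zxz{e_i}0{c_i'}{d_i'},\qquad|c_i'|_v,|d_i'|_v\ll1,\qquad|e_i|_v\ll1/M_v .
\]
The last bound holds because $e_i=(c_i-x_id_i)-\alpha_i(c_i'-x_id_i')$, where $x_i\in\mathcal X_g$ is a point for which $\gamma_i$ occurs. All implied constants are $1$ at finite places. Let $*$ denote the adjugate, and put $\beta=\alpha_2-\alpha_1$, so that $|\beta|_v\le1/(M_vR_v)$. Then
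\[
(\gamma_1g)^*(\gamma_2g)=\zxz{d_1'}0{-c_1'}{e_1}\zxz{e_2+\beta c_2'}{\beta d_2'}{c_2'}{d_2'} .
\]
Its entries are $\ll1/M_v$, and its upper right entry is $\ll1/(M_vR_v)$.

For $R'$ as in the definition of good points, define $\mathcal B_{R'}(X)$ as follows. Put $X_\infty=X$ and $X_p=1$. Then $\mathcal B_{R'}(X)$ is the set of $\delta\in M_2(\Q)$ such that, at every place $v$, the entries of $g^{-1}\delta g$ are at most $X_v$ and the upper right entry is at most $X_v/R'_v$. This set lies in $M_2(\Z)$. We have just shown that
\[
\delta=\gamma_1^*\gamma_2/M_f\in\mathcal B_R(O(H)),\qquad\det\delta\ne0 .
\]

\emph{Claim: $\#\mathcal B_{R'}(X)\ll Z^6X^2$ for $1\le X\le X_0:=Z^3R'^{1/2}$.}

First take $X=X_0$. Apply Poisson summation on $M_2(\A)$ for the trace form, using a majorant at infinity whose Fourier transform is supported in the dual box. The zero frequency contributes $O(X_0^4/R')=O(Z^6X_0^2)$. Any other frequency is a nonzero $\delta'\in M_2(\Q)$ for which the lower left entry of $g^{-1}\delta'g$ is at most $R'_v/X_v$, and the other entries are at most $1/X_v$. By the product formula, $\delta'$ has trace and determinant zero. So there are $t\in\Q^\times$ and a nonzero $\xi\in\Q^2$ such that, with $\xi g=(c,d)$,
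\[
g^{-1}\delta'g=\frac t{\det g}\zxz{cd}{d^2}{-c^2}{-cd}.
\]
This forces $\Ht_\rho(g)\ge X_0/R'^{1/2}=Z^3$ for $\rho_v=R_v'^{-1/2}$, which is impossible as $g$ is good. So the claim holds at $X_0$.

In general, $\mathcal B_{R'}(X)$ is the set of points of a fixed lattice in the dilate by $X$ of a fixed symmetric convex body. Its cardinality is $\asymp\prod_i(1+X/\lambda_i)$, where the $\lambda_i$ are the successive minima. If $\lambda_2\le X$, this is $\ll(X/X_0)^2\#\mathcal B_{R'}(X_0)$. Otherwise the set consists of $O(X)$ multiples of the identity matrix. This proves the claim.

Let $r$ be the greatest common divisor of the entries of $\delta$. Then $\delta/r\in\mathcal B_{R'}(O(H/r))$, where $R'_f=R_f/(r,R_f)$. Since $\det(\delta/r)$ is a nonzero integer, $r\ll H$. The claim applies, by \eqref{H}. So there are $\ll Z^6H^2/r^2$ possibilities for $\delta$.

Now fix $\delta$. The row lattice of $\gamma_2$ lies between $\Z^2M_f\delta$ and $\Z^2$. The quotient of these two lattices is $\Z/n_1\times\Z/n_2$, with $n_1=M_fr$ dividing $n_2$. It has $\sum_{a\mid n_1,\,b\mid n_2}(a,b)\pl M_fr$ subgroups. By \eqref{gam}, each row lattice has $\ll Z^{11}M_\infty$ admissible bases $\gamma_2$. Finally $\gamma_2$ and $\delta$ determine $\gamma_1$. The total is
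\[
\pl\sum_{r\ll H}Z^6H^2r^{-2}\cdot M_fr\cdot Z^{11}M_\infty\pl Z^{17}MH^2 .
\]
This proves Lemma \ref{energy}, and with it Proposition \ref{PA}.

\section{Proof of Proposition \ref{PB}}\label{s6}

In this section and the next, $R\le Z^A$, and exponents $O(1)$ may depend on $A$. In particular $H\le Z^{O(1)}$.

\subsection{Preparations}\label{prep}
By \eqref{sieve}, $\E=\sum_{e\mid q_0}\mu(e)\E_e$, where $\E_e$ is formed with $\theta_e$. We have $\E_e(g)\ll n_\rho(g,c_0e/H)$ for an absolute $c_0>0$. Here $\rho_p=1/p$ for $p\mid e$, and $\rho_v=M_v$ otherwise. By Lemma \ref{mass}, the terms with $e>Z$ contribute $\pl1/Z$ in Lemma \ref{period}.

From now on we take $x_v=0$ for $v\in S_2$, so that $\phi_2=\phi_{2,x}$ is fixed. We also fix $e\le Z$, and write $\E,\E_0$ for the series formed with $\theta_e$. By \eqref{H}, it suffices to show that
\begin{equation}\label{target}
I(x):=\int_{[G]}\phi_{1,x}\overline{\phi_2}(g\,\nb(x))\,\E(g)\,dg\qquad\text{satisfies}\qquad\Av_x|I(x)|\pl Z^{-30}.
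\end{equation}

The function $\E$ is $O(Z^{O(1)})$. It is also orthogonal to all characters. Indeed, unfolding shows that $\langle\E,\beta\rangle$ vanishes unless $\beta=|\cdot|^{i\tau}$, and in that case it is a multiple of the integral \eqref{vanish}.

For $(n,q)=1$, let $t_n\in G(\A)$ be $a(n)$ at the primes dividing $n$, and $1$ elsewhere. By \eqref{mix}, for every character $\beta$ of $[G]$,
\begin{equation}\label{Edecay}
\int_{[G]}\E^{t_n}\overline\E\,\beta\ll Z^{O(1)}n^{-1/3}.
\end{equation}

We use the amplifier of \cite{DFI} in the following form.

\begin{lem}\label{amp}
Let $L\ge Z$. There are complex numbers $c_n$, supported on $n\le16L^4$ with $(n,q)=1$, such that
\[
\sum|c_n|\ll L^2,\qquad\sum|c_n|n^{-2/3}\ll L^{-1/3},\qquad\Big|\int_{[G]}\phi F\Big|^2\le\|\phi\|^2\sum_nc_n\langle F^{t_n},F\rangle .
\]
The last inequality holds for all $K^S$-invariant $\phi\in\pi_1$, and all $K^S$-invariant square-integrable $F$ with central character $\omega_1^{-1}$.
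\end{lem}
\begin{proof}
For a prime $\ell\nmid q$, let $T_{\ell^j}F(g)=\int_{K_\ell}F(gk\,t_{\ell^j})\,dk$. Then $\int\phi\,T_{\ell^j}F=\vartheta_{\ell^j}\int\phi F$, where
\[
|\vartheta_\ell|=\frac{\sqrt\ell\,|\lambda_1(\ell)|}{\ell+1},\qquad|\vartheta_{\ell^2}|\ge\frac{\ell+1-\ell|\lambda_1(\ell)|^2}{\ell(\ell+1)} .
\]
So there are $j\in\{1,2\}$ and a set of $\gg L/\log L$ primes $\ell\in[L,2L]$ on which $|\vartheta_{\ell^j}|\gg L^{-j/2}$. Apply the Cauchy--Schwarz inequality to $\int\phi\,\Av_\ell\vartheta_{\ell^j}^{-1}T_{\ell^j}F$, and expand the square.

The pairs $\ell\ne\ell'$ give $n=(\ell\ell')^j$, with total weight $O(L^j)$. They contribute $O(L^{-j/3})$ to $\sum|c_n|n^{-2/3}$. The diagonal terms are
\[
\|T_{\ell^j}F\|^2=\sum_{i=0}^jO(\ell^{i-j})\langle F^{t_{\ell^{2i}}},F\rangle,
\]
and they contribute $O(L^{-1}\log L)$.
\end{proof}

\subsection{Equidistribution against bounded functions}
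\begin{lem}\label{equi}
There is an absolute $\delta_1>0$ with the following property. Let $t=t_n$, with $n\le C^{O(1)}$. Let $\Psi$ be a function on $[G]$ that is invariant under $K_p$ for $p\in S_1$, and under $K^S\cap tK^St^{-1}$. Suppose that $|\Psi|\le X$. If $\infty\in S_1$, suppose also that the first archimedean derivatives of $\Psi$ are at most $X$. Then
\[
\int_{[G]}\E^t\overline\E\,\Psi-\sum_\beta\Big(\int_{[G]}\E^t\overline\E\,\beta\Big)\Big(\int_{[G]}\Psi\beta\Big)\pl X(Zn)^{O(1)}M'^{-\delta_1}.
\]
\end{lem}

The point is that nothing is assumed about $\Psi$ at the places of $S_2$.

\begin{proof}
The characters of $[G]$ are quadratic, and those occurring in $\Psi$ are unramified outside $qn$. So there are $\pl1$ of them, and we may subtract them. We thus assume that $\Psi$ is orthogonal to all characters, and that $X=1$. Let $\Theta$ denote any quantity that is $(Zn)^{O(1)}$, and put $\Psi_m(g)=\Psi(g\,a(m)^{-1})$.

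We must bound $\int\E_0^t\overline{\E_0}\,\Psi_m$. The product $\E_0^t\overline{\E_0}$ is a sum over pairs of vectors $\xi,\xi'$. We apply \eqref{mix} with $T=S_1$, and absorb the $S_2$-components of $a(m)$ into the test function.

\emph{Parallel pairs.} If $\xi=r\xi'$, then $r$ is a unit away from $n$. So the product of the two weights $\theta_e$ is
\[
\omega_S(r)^{-1}|\theta_e(d')|^2=\omega_S(r)^{-1}\sum_{e'\mid q/q_0}\mu(e')1_{ee'\mid d'} .
\]
Let $D_{e'}$ be the function on $[G]$ given by the term $e'$. By Lemma \ref{mass}, as in \S\ref{prep}, its $L^1$-norm is $\pl\Theta/e'$. At the primes dividing $q$, it is invariant under the principal congruence subgroup of level $ee'$. The oscillation of $\omega_\infty$ has cancelled, so $D_{e'}$ and its first derivatives are $O(\Theta)$. By \eqref{mix},
\[
\int D_{e'}\Psi_m\pl\Theta\min(1/e',\ e'^{3/2}M'^{-1/3})\le\Theta M'^{-2/15}.
\]
There are $\pl1$ values of $e'$.

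\emph{Independent pairs.} These are the rows of the matrices in $G(\Q)$. After unfolding, they contribute a constant multiple of
\[
\mathcal I=\int_{G(\A)/\R_{>0}}F(h)\Psi_m(h)\,dh .
\]
Here, if $h$ has rows $h_i=(c_i,d_i)$, then
\[
F(h)=\theta_e(d_1)\overline{\theta_e(d_2)}\ \Omega\Big(\frac{h_{1,\infty}}{\sqrt{H|\det h|/n}}\Big)\,\overline\Omega\Big(\frac{h_{2,\infty}}{\sqrt{H|\det h|}}\Big)
\]
when $(h_1t)_f$ and $h_{2,f}$ are primitive in $\hat\Z^2$, and $F(h)=0$ otherwise.

Normalize $|\det h|=1$. On the support of $F$, the matrix $nh_f$ is integral and $\|h_\infty\|\le\Theta$. It follows that $\|h_\infty^{-1}\|\le\Theta$, and that $h_f^{\pm1}$ have a common denominator at most $\Theta$. So the support lies in a product set $\mathcal D_S\times\mathcal D^S$ of volume at most $\Theta$, with both factors defined by bounds of this kind.

Let $L>\Theta$ be a parameter, at most $M'$. By the pigeonhole principle, some interval of length $L^{1/2}$ in $[L,2L]$ contains $\gg L^{1/2}/\log L$ primes not dividing $q$. Fix one such prime $\ell_0$, and let $\ell,\ell'$ run over the others. Put
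\[
s_\ell=\operatorname{diag}(\ell/\ell_0,\ \ell_0/\ell)\in G(\Q),
\]
with components $s_{\ell,S}$ at $S$ and $s_\ell^S$ outside $S$. Then
\[
F(s_{\ell,S}h)=\omega_S(\ell/\ell_0)^{-2}F(h)+O(L^{-1/2}),\qquad\Psi_m(s_{\ell,S}h)=\Psi_m((s_\ell^S)^{-1}h).
\]
Substitute $s_{\ell,S}h$ for $h$ in $\mathcal I$, average over $\ell$, and apply the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{CS}
|\mathcal I|^2\ll\frac\Theta L+\Theta\sup_{h^S\in\mathcal D^S}\Av_{\ell,\ell'}\Big|\int F^+(h_S)\,\Psi_{\ell,\ell'}(h_S\,a(m)^{-1})\,dh_S\Big| ,
\end{equation}
where
\[
\Psi_{\ell,\ell'}(g)=\Psi(g(s_\ell^S)^{-1}h^S)\,\overline{\Psi(g(s_{\ell'}^S)^{-1}h^S)} .
\]
Here $F^+\ge1_{\mathcal D_S}$ is a smooth nonnegative majorant, supported in a set of the same shape as $\mathcal D_S$, with first derivatives $O(\Theta)$. We take it right invariant under $K_p$ for all $p\mid q$. The character $\omega$ has now disappeared.

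The function $\Psi_{\ell,\ell'}$ is invariant under a subgroup $K'\subset K^S$ that contains the scalars and has index at most $\Theta L^{O(1)}$. So the integral in \eqref{CS} is a constant multiple of $\int_{[G]}\mathcal P(g)\Psi_{\ell,\ell'}(g\,a(m)^{-1})\,dg$, where
\[
\mathcal P(g)=\frac1{\operatorname{vol}K'}\sum_{\gamma\in G(\Q)}(F^+\otimes1_{K'})(\gamma g).
\]
The function $\mathcal P$ is $K_p$-invariant for $p\mid q$, and has $L^1$-norm at most $\Theta$. It and its first derivatives are at most $\Theta L^{O(1)}$. The exponents of $L$ here are absolute. Only $\pl1$ characters $\beta$ occur in $\mathcal P$. By \eqref{mix}, the integral is
\[
\pl\Theta\max_\beta|\langle\Psi_{\ell,\ell'},\beta\rangle|+\Theta L^{O(1)}M'^{-1/3}.
\]

Since $L>\Theta$, we have $h_\ell\in K_\ell$, and $\Psi$ is $K_\ell$-invariant. For $\ell\ne\ell'$, we apply \eqref{mix} once more, at the single prime $\ell$. It gives $\langle\Psi_{\ell,\ell'},\beta\rangle\ll L^{-2/3}$. The pairs $\ell=\ell'$ form a proportion $\pl L^{-1/2}$. Hence
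\[
|\mathcal I|^2\pl\Theta\big(L^{-1/2}+L^{O(1)}M'^{-1/3}\big).
\]
Take $L$ to be a small absolute power of $M'$. If that power does not exceed $\Theta$, the lemma is trivial.
\end{proof}

\subsection{Truncation and conclusion}
We prove \eqref{target} in three steps.

\emph{Step 1: enlarging the average.} Let $b=n(z)a(y)$ be an element of $\prod_{v\in S_1}G(\Q_v)$, subject to the following conditions. At finite places, $y\in\Z_p^\times$ and $z\in eR_p\Z_p$. At infinity, $|y-1|$ and $|z|$ are at most a large negative power of $Z$.

The matrix $a(m)^{-1}b\,a(m)$ sends $d$ to $d+cz/m$. Since $Y_v\ll M_vR_v$, the finite components of $b$ fix $\E$, and $\E^b=\E+O(Z^{-30})$ pointwise. Substituting $gb$ for $g$ gives, with $u=b\,\nb(x)$,
\[
I(x)-\int_{[G]}\phi_{1,x}\overline{\phi_2}(gu)\,\E(g)\,dg\pl Z^{-30}.
\]
These elements $u$ fill a set $\mathcal U\subset\prod_{v\in S_1}\PGL_2(\Q_v)$ of Haar measure at least $Z^{-O(1)}$. On it, $db\,dx$ is a Haar measure.

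Choose $\kappa=\prod_{v\in S_1}\kappa_v\ge1_{\mathcal U}$. Here $\kappa_p$ is the indicator function of the image of $K_p$, and $\kappa_\infty\geq0$ is a fixed smooth function of compact support. Let $\mathcal O$ be the support of $\kappa$.

\emph{Step 2: truncating $\phi_2$.} For a parameter $X$, put
\[
\varrho(g)=\int_{\mathcal O^{-1}\mathcal O}|\phi_2(gu)|^2du,\qquad\phi^\flat=\phi_2\cdot1_{\varrho\le X}.
\]
If $\phi^\flat(gu_0)\ne0$ for some $u_0\in\mathcal O$, then $g\mathcal O\subset gu_0\mathcal O^{-1}\mathcal O$. Therefore
\begin{equation}\label{flat}
\int_{\mathcal O}|\phi^\flat(gu)|^2du\le X\qquad\text{for all }g .
\end{equation}

We claim that $\phi_{1,x}$ has little mass on the set $\{\varrho>X\}$. Let $\eta$ be any fixed negative power of $Z$. By Proposition \ref{local}(4), there is a set $\mathcal U'\subset\prod_{v\notin S_1}\PGL_2(\Q_v)$ such that
\[
\big\|\,|\phi_{1,x}^{u'}|-|\phi_{1,x}|\,\big\|\pl\eta\qquad(u'\in\mathcal U').
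\]
It has measure at least $(\eta/Z)^{O(1)}$, and lies in a fixed compact set. Hence
\[
\int_{\varrho>X}|\phi_{1,x}|^2\pl\eta^2+\int_{[G]}|\phi_{1,x}(g)|^2\,\Av_{u'}1_{\varrho(gu'^{-1})>X}\,dg .
\]
The set $\Ht(g)>\eta^{-2}$ contributes $\pl\eta^2$, by Lemma \ref{mass}. For the other $g$, we note that $\Av_{u'}\varrho(gu'^{-1})$ is an integral of $|\phi_2|^2$ over $g$ times a bounded set at \emph{all} places, divided by the measure of $\mathcal U'$. It is therefore $\pl(Z/\eta)^{O(1)}$.

By Markov's inequality, the whole mass is $\pl\eta^2$ once $X\ge(Z/\eta)^{O(1)}$. Since $\E\ll Z^{O(1)}$, we conclude the following. If $X$ is a large enough power of $Z$, we may replace $\phi_2$ by $\phi^\flat$ in Step 1, with an error $\pl Z^{-30}$.

\emph{Step 3: amplification.} Apply Lemma \ref{amp} to $\phi=\phi_{1,x}^u$ and $F(g)=\overline{\phi^\flat(gu)}\,\E(g)$. The right side of that lemma is nonnegative, so we may extend the average over $\mathcal U$ to an integral against $\kappa$. This gives
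\begin{equation}\label{final}
\big(\Av_x|I(x)|\big)^2\pl Z^{-60}+Z^{O(1)}\sum_n|c_n|\,\Big|\int_{[G]}\E^{t_n}\overline\E\,\Psi_n\Big| ,
\end{equation}
where
\[
\Psi_n(g)=\int\kappa(u)\,\overline{\phi^\flat(gt_nu)}\,\phi^\flat(gu)\,du .
\]
By \eqref{flat}, $\Psi_n$ satisfies the hypotheses of Lemma \ref{equi} with bound $O(X)$. The archimedean derivatives fall on $\kappa$.

As $\phi_2$ is cuspidal, for any character $\beta$ with $\beta^2=\omega_2$ we have
\[
|\langle\phi^\flat,\beta\rangle|\le\|\phi_2\|\operatorname{vol}\{\varrho>X\}^{1/2}\pl X^{-1/2}.
\]
Only $\pl1$ such characters are unramified outside $S$. So \eqref{mix} gives $\int\Psi_n\beta\pl n^{-1/3}+X^{-1}$ for the characters $\beta$ of $[G]$. Suppose that $X\ge L^2$. Then, by \eqref{Edecay}, the main term in Lemma \ref{equi} is $\pl Z^{O(1)}n^{-2/3}$. The sum in \eqref{final} is therefore
\[
\pl Z^{O(1)}L^{-1/3}+X(ZL)^{O(1)}M'^{-\delta_1}.
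\]
The exponent of $Z$ in the first term, like that in \eqref{final}, does not depend on $L$ or $X$. Choose $L$ to be a large power of $Z$, then $X$ a larger power, and finally $A'$. This proves \eqref{target}, and hence Proposition \ref{PB}.

\section{Proof of Proposition \ref{PC}}\label{s7}

\subsection{A bound for local integrals}
For $g\in\PGL_2(\Q_v)$, write $\|g\|=|y|$ if $g\in K_va(y)K_v$ with $|y|\ge1$. The next lemma is a form of the local convexity bound of \cite{NPS}. What matters here is that it holds for every vector.

\begin{lem}\label{loc}
Let $\pi$ be a tempered irreducible representation of $G(\Q_v)$, and let $W\in\pi$ be a smooth unit vector. Then, uniformly in $v$,
\[
\int_{\PGL_2(\Q_v)}|\langle\pi(g)W,W\rangle|^2\|g\|^{-1/3}dg\ll_\epsilon C(\pi\times\tilde\pi)^{-1/2+\epsilon}.
\]
\end{lem}
\begin{proof}
For $\operatorname{Re}s>0$ put
\[
J(s)=\int_{K_v}\int|W(a(y)k)|^2|y|^{s-1}d^\times y\,dk,
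\]
so that $J(1)=1$. Let $\varphi_s(g)=\int_{K_v}\mathsf h(kg)^sdk$ be the spherical function, where $\mathsf h(zn(x)a(y)k)=|y|$. Since $\mathsf h(kg)\ge\|g\|^{-1}$, we have $\|g\|^{-1/3}\le\varphi_\epsilon(g)$ for $0<\epsilon<1/3$.

There is a constant $c_v\asymp1$ such that
\[
\int|\langle\pi(g)W,W\rangle|^2\varphi_s(g)\,dg=c_vJ(s)J(1-s).
\]
This is \cite[Lemma 3.4.2]{MV} on $\operatorname{Re}s=1/2$, and both sides are holomorphic in $0<\operatorname{Re}s<1$.

Now $\zeta_v(2s)J(s)$ is a local Rankin--Selberg integral for $\pi\times\tilde\pi$, with a self-dual Schwartz function. Its functional equation \cite{Ja,Ja2}, with Stirling's formula when $v=\infty$, gives
\[
J(\epsilon)\ll_\epsilon C(\pi\times\tilde\pi)^{-1/2+\epsilon}J(1-\epsilon).
\]
H\"older's inequality gives $J(1-\epsilon)\le J(\epsilon)^{\epsilon/(1-\epsilon)}$. Combining the two inequalities, we get $J(1-\epsilon)\ll_\epsilon1$. The lemma follows on taking $s=\epsilon$.
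\end{proof}

\subsection{Spectral expansion}
We use the reductions of \S\ref{prep}, now with $x=0$. It suffices to prove that $I(0)\pl Z^{-30}$. Lemma \ref{amp} with $F=\overline{\phi_2}\E$ gives
\begin{equation}\label{last}
|I(0)|^2\pl\sum_n|c_n|\,\Big|\int_{[G]}\phi_2\overline{\phi_2^{t_n}}\,\mathcal K_n\Big|,\qquad\mathcal K_n=\E^{t_n}\overline\E .
\end{equation}
Take $L$ to be a power of $Z$. Since $Y\ll MR\le Z^A$, the function $\mathcal K_n$ has level at most $(ZL)^{O(1)}$. Its archimedean derivatives of order $j$ are $\ll_j(ZL)^{O(j+1)}$.

Expand $\mathcal K_n$ spectrally. By \eqref{Edecay} and \eqref{mix}, the characters contribute $\pl Z^{O(1)}n^{-2/3}$ to the integral in \eqref{last}.

For the rest of the spectrum, use orthonormal bases of $K$-finite pure tensors $\Psi\in\sigma$. Let $d(\Psi)$ be the product of the level of $\Psi$, the conductor $C(\sigma)$, and $1+|k|$, where $k$ is the weight of $\Psi$. We apply Ichino's formula \cite{Ic} when $\sigma$ is cuspidal, and its Rankin--Selberg analogue \cite[\S4.4]{MV} otherwise. They give
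\[
\Big|\int_{[G]}\phi_2\overline{\phi_2^{t_n}}\,\Psi\Big|^2\pl d(\Psi)^{O(1)}\,|L(1/2,\pi_2\times\tilde\pi_2\times\sigma)|\prod_v|I_v| .
\]
The product is over $S$ and the primes dividing $n$ or the level of $\Psi$. The factor $I_v$ is the integral over $\PGL_2(\Q_v)$ of the product of the three normalized diagonal matrix coefficients.

The matrix coefficient of $\Psi_v$ is $\ll\dim(K_v\Psi_v)\|g\|^{-1/3}$, by the local bound underlying \eqref{mix}. The Cauchy--Schwarz inequality and Lemma \ref{loc} therefore give
\[
\prod_v|I_v|\pl d(\Psi)^{O(1)}C(\pi_2\times\tilde\pi_2)^{-1/2}.
\]
By \eqref{hyp}, the triple integral is thus $\pl d(\Psi)^{O(1)}C(\pi_2\times\tilde\pi_2)^{-\delta_0/2}$. Here and below the exponents may depend on $A_0$.

Apply Bessel's inequality to derivatives of $\mathcal K_n$, and use Weyl's law. This shows that the spectral sum of $d(\Psi)^{O(1)}|\langle\mathcal K_n,\Psi\rangle|$ is at most $(ZL)^{O(1)}$. Hence \eqref{last} becomes
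\[
|I(0)|^2\pl Z^{O(1)}L^{-1/3}+(ZL)^{O(1)}C(\pi_2\times\tilde\pi_2)^{-\delta_0/2}.
\]
Choose $L$ to be a large power of $Z$, and then choose $A'$. This proves Proposition \ref{PC}, and completes the proof of Theorems \ref{main}, \ref{reduction} and \ref{theta}.

\end{document}
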